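\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{trace}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ii}{\mathrm i}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathcal D}
\newcommand{\AV}{\mathcal A}
\newcommand{\CC}{\mathcal C}

\begin{document}
\title{A Schur--Horn Theorem for Normal Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
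Let $\lambda$ be a list of $n$ complex numbers. We describe the set of
diagonals of the normal matrices with eigenvalue list $\lambda$. For
non-collinear $\lambda$ this was previously known only when $n=3$.

Suppose that the eigenvalues lie in order on the boundary of a convex set,
as they do for a unitary matrix or for a matrix with three-point spectrum.
Then the diagonals are exactly the rearrangements of the vectors $MS\lambda$.
Here $S$ belongs to the closure of an explicit $(2n-3)$-parameter family of
matrices, the entrywise squares of orthogonal Cauchy matrices, and $M$
averages over a chain of partitions. For other spectra the Cauchy matrices
are replaced by Poisson kernels of finitely connected plane domains.

As a consequence we obtain a necessary and sufficient condition for a sequence
that accumulates rapidly at the vertices of a convex polygon to be the diagonal
of a normal operator with those vertices as its spectrum. This accounts for
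all of the obstructions that were left undetermined by Arveson.
\end{abstract}
\maketitle

\section{Introduction.}\label{S:in}

For $\lambda=(\lambda_1,\dots,\lambda_n)\in\C^n$, let $\DD(\lambda)\subseteq\C^n$
be the set of diagonals of the normal $n\times n$ matrices whose eigenvalue list
is $\lambda$. When the $\lambda_j$ are collinear, the Schur--Horn theorem
\cite{Schur}, \cite{Horn} identifies $\DD(\lambda)$ as the convex hull of the
rearrangements of $\lambda$. In every other case $\DD(\lambda)$ fails to be
convex \cite{AS}. Williams \cite{Wil} described it for $n=3$; see also
\cite{AP}. For $n\geq4$ the problem has remained open, as is recorded in
\cite{LW} and \cite{BJ2}.

The same difficulty arises in infinite dimensions. Let $X$ be the vertex set of
a convex polygon, and let $\DD(X)$ consist of the diagonals of the normal
operators on $\ell^2$ whose spectrum and essential spectrum both equal $X$.
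Extending the integrality condition in Kadison's theorem on projections
\cite{Kad}, Arveson proved the following.

\begin{thm}[\cite{Arv}]\label{inThm}
Let $d\in\DD(X)$, and suppose that $\sum_i|d_i-\xi_i|<\infty$ for some sequence
$\xi_i\in X$. Then $\sum_i(d_i-\xi_i)$ belongs to the additive group generated
by $X-X$.
\end{thm}

He showed that the converse fails for a triangle, and left open what the other
obstructions are. Later, Loreaux \cite{Lor} identified the integers in
Theorem \ref{inThm} as essential codimensions, and Bownik and Jasper \cite{BJ1}
settled the self-adjoint problem for all finite spectra. Approximate
descriptions for normal operators were found by Kennedy and Skoufranis \cite{KS}
and by Massey and Ravichandran \cite{MR}. M\"uller and Tomilov \cite{MT} proved
that a sequence in the interior of the polygon is a diagonal whenever its
distances to the boundary are not summable. For non-collinear $X$, none of
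these results decides which of the sequences in Theorem \ref{inThm} are diagonals.

Our answer to both problems involves two families of doubly stochastic matrices.
Given real nodes $\mu_1<x_1<\mu_2<x_2<\dots<\mu_n<x_n$, put
\begin{equation}\label{inEq1}
s_{ij}=\prod_{k\neq j}\frac{x_i-\mu_k}{\mu_j-\mu_k}\
\prod_{k\neq i}\frac{\mu_j-x_k}{x_i-x_k},\qquad 1\leq i,j\leq n.
\end{equation}
We call $(s_{ij})$ a {\em squared Cauchy matrix}, and we write $\CC_n$ for the
closure of the set of these matrices. The expression (\ref{inEq1}) is unchanged
when a M\"obius transformation is applied to the nodes, so for $n\geq2$ it
depends on $2n-3$ parameters.

Next, for a partition $\pi$ of $\{1,\dots,n\}$, let $E_\pi$ be the orthogonal
projection of $\C^n$ that replaces each coordinate by the mean over its block.
We write $\AV_n$ for the compact set of convex combinations
\begin{equation}\label{inEq2}
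M=t_1E_{\pi_1}+\dots+t_mE_{\pi_m}
\end{equation}
in which each $\pi_{k+1}$ refines $\pi_k$. One can always take $m\leq n$.

The main result (Theorem \ref{dgThm2}) concerns eigenvalues that lie in order on
the boundary of a convex set, with any multiplicities. It asserts that
$$
\DD(\lambda)=\{\text{rearrangements of }MS\lambda:\ M\in\AV_n,\ S\in\CC_n\}.
$$
This covers every unitary matrix and every normal matrix with three-point
spectrum. When some eigenvalues lie inside the convex hull of the others, the
real line in (\ref{inEq1}) is replaced by the boundary of a plane domain with
at most one hole for each such eigenvalue (Theorem \ref{dgThm1}).
In Theorem \ref{opThm} we deduce a necessary and sufficient condition for the
sequences considered by Arveson to belong to $\DD(X)$.

The proof has three steps. Averaging reduces the problem to boundary points of
$\DD(\lambda)$ that have an exterior normal with distinct entries. At such a
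point, the first variation produces a real pencil of normal matrices, and hence
a real algebraic space curve. The second variation shows that the real tangent
planes of this curve meet it only in real points. That forces one half of the
curve to be planar, and to be a union of discs in the convex case.

Several ideas come from earlier work. The averaging argument of
Lemma \ref{avLem} is the one behind Tsing's star-shapedness theorem \cite{Tsi}.
Proposition \ref{hcProp2} is a form of the determinantal representation theorem
of Helton and Vinnikov \cite{HV}, extended to space curves by Shamovich and
Vinnikov \cite{SV}; our proof follows the method of Hanselka \cite{Han}. Smooth
space curves with the above property of tangent planes are the maximally writhed
links of Mikhalkin and Orevkov \cite{MO}, and their classification suggested
Section \ref{S:tp}. Our curves may be singular and reducible, so we argue
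directly. Hyperbolic plane curves were used by Speyer \cite{Spe} in connection
with eigenvalues of sums of Hermitian matrices.

\section{Averaging.}\label{S:av}

In this section we show that $\DD=\DD(\lambda)$ is generated by certain special
points. Here $\lambda\in\C^n$ is arbitrary and $|\cdot|$ is the Euclidean norm.

A nonzero vector $a\in\C^n$ is a {\em proximal normal} at $d\in\DD$ if $d$ is a
point of $\DD$ nearest to $d+a$. Equivalently,
\begin{equation}\label{avEq1}
\re\langle a,d'-d\rangle\leq\tfrac12|d'-d|^2,\qquad d'\in\DD .
\end{equation}
We call $d$ {\em special} if it has a proximal normal whose entries are pairwise
distinct, and we write $\mathcal E$ for the closure of the set of special points.

\begin{prop}\label{avProp}
$\DD=\{Mx: M\in\AV_n,\ x\in\mathcal E\}$.
\end{prop}

The inclusion $\supseteq$ comes from the following observation.

\begin{lem}\label{avLem}
$M\DD\subseteq\DD$ for every $M\in\AV_n$.
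\end{lem}

\begin{proof}
Let $\tau_{ik}$ exchange the coordinates $i$ and $k$. The numerical range of a
$2\times2$ matrix contains the segment joining its diagonal entries. By changing
two basis vectors we see that $s\mathbf 1+(1-s)\tau_{ik}$ preserves $\DD$ for
$0\leq s\leq1$. Hence so does $\exp t(\tau_{ik}-\mathbf 1)$ for $t\geq0$. Now
$$
E_\pi-\mathbf 1=\sum_{G\in\pi}\frac1{|G|}\sum_{i,k\in G,\ i<k}(\tau_{ik}-\mathbf 1).
$$
Since $\DD$ is compact, the Lie product formula shows that
$E_\pi+r(\mathbf 1-E_\pi)$ preserves $\DD$ for $0\leq r\leq1$.

If $M$ has the form (\ref{inEq2}) and all of its partitions refine $\pi$, then
\begin{equation}\label{avEq2}
\bigl(E_\pi+r(\mathbf 1-E_\pi)\bigr)M=(1-r)E_\pi+rM .
\end{equation}
The lemma follows by induction on the length of the chain.
\end{proof}

\begin{proof}[Proof of Proposition \ref{avProp}]
Let $\mathcal E_\pi$ be the set of vectors $Mx$, where $x\in\mathcal E$ and $M$
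has the form (\ref{inEq2}) with all of its partitions refining $\pi$. This is a
compact set. We prove the following assertion.

{\em If $a$ is a proximal normal at $d$, and $\pi$ is the partition into level
sets of $i\mapsto a_i$, then $d\in\mathcal E_\pi$.}

This suffices, because the coordinate sum is constant on $\DD$, so that
$(1,\dots,1)$ is a proximal normal at every point. The assertion is clear when
$\pi$ consists of singletons. Suppose that it does not, and assume inductively
that the assertion holds for all strictly finer partitions.

Write $E=E_\pi$. Choose a nonzero $\xi\in\ker E$ and $\sigma\in\{0,1\}$ with
$d=Ed+\sigma\xi$. Let $s\geq\sigma$ be the largest number for which
$d^*=Ed+s\xi$ belongs to $\DD$. Then $d=Td^*$, where $T=E+r(\mathbf 1-E)$ for
some $r\in[0,1]$. The contraction $T$ fixes $a$ and preserves $\DD$, so
$$
|d^*+a-d'|\geq|d+a-Td'|\geq|a|,\qquad d'\in\DD .
$$
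Thus $a$ is a proximal normal at $d^*$. It follows that $d^*$ is the only point
of $\DD$ nearest to $d^*+ta$ when $0<t<1$. Put $c=d^*+a/2$.

We claim that arbitrarily close to $c$ there is a point $z$, with a nearest
point $d'\in\DD$, such that $z-d'$ is not in the range of $E$. Suppose not.
The function $\rho(z)=\dist(z,\DD)^2$ is locally Lipschitz, and wherever it is
differentiable its gradient is $2(z-d')$. Near $c$ this is orthogonal to $\xi$.
Hence $\rho(z+\epsilon\xi)=\rho(z)$ for all $z$ near $c$ and all small
$\epsilon>0$. Let $d''\in\DD$ be nearest to $c+\epsilon\xi$, and put
$b=c+\epsilon\xi-d''$. Then $|b|=|a|/2$, and for small real $t$ of either sign,
$$
|b+ta|^2\geq\rho(c+\epsilon\xi+ta)=\rho(c+ta)=(\tfrac12+t)^2|a|^2 .
$$
Therefore $\re\langle b,a\rangle=|a|^2/2=|a||b|$, and $b=a/2$. This gives
$d^*+\epsilon\xi=d''\in\DD$, contrary to the choice of $s$.

Let $z\to c$ through points given by the claim. Then $d'\to d^*$, and the
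proximal normals $z-d'$ tend to $a/2$. Their level sets eventually refine $\pi$,
and they do so strictly. By induction $d'\in\mathcal E_\pi$, and hence
$d^*\in\mathcal E_\pi$. Finally $d=Td^*\in\mathcal E_\pi$ by (\ref{avEq2}).
\end{proof}

\section{Hyperbolic curves.}\label{S:hc}

In this section we associate a curve with each special point, and then
construct real matrices from the curve. It is convenient to regard complex
numbers such as $\lambda_j$ and $d_i$ as points of $\R^2$, and a normal matrix
as the commuting Hermitian pair $B=(B_1,B_2)$ of its real and imaginary parts.
For pairs of numbers or matrices we write $N\wedge B=N_1B_2-N_2B_1$.

\begin{defn}\label{hcDef}
A {\em hyperbolic curve} of degree $n$ consists of a compact Riemann surface
$C$, possibly disconnected, an antiholomorphic involution $p\mapsto\bar p$ with
fixed set $\Gamma$, and meromorphic functions $u$ and $y=(y_1,y_2)$ that are
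real, in the sense that $f(\bar p)=\overline{f(p)}$. We require that
\begin{enumerate}
\item[(i)] $u$ is nonconstant on each component and has total degree $n$, and
$u^{-1}(\R\cup\{\infty\})=\Gamma$;
\item[(ii)] the poles of $y_1,y_2$ are simple and lie among those of $u$.
\end{enumerate}
\end{defn}

The set $\Gamma$ is a disjoint union of smooth circles. At a ramification point
the preimage of the real line would have crossing branches, so $u$ is unramified
on $\Gamma$. Thus $u$ maps each circle onto $\R\cup\{\infty\}$ as a covering. It
has $n$ simple poles $\mu_1,\dots,\mu_n$ and $n$ simple zeros $x_1,\dots,x_n$,
and these alternate along each circle. We write $D=\mu_1+\dots+\mu_n$ for the
divisor of poles.

Each component $C'$ of $C$ meets $\Gamma$, and so is itself a hyperbolic curve.
Put $\Omega=\{\im u>0\}$, $\Omega'=\Omega\cap C'$ and $\Gamma'=\Gamma\cap C'$.
The set $\Omega'$ is connected, because it is homeomorphic to the interior of
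the connected bordered surface $C'/(p\sim\bar p)$.

Define $\R^2$-valued functions $\beta$ and $\nu$ on $\Omega\cup\Gamma$ by
\begin{equation}\label{hcEq1}
\beta=\frac{\im y}{\im u}\ \text{ on }\Omega,\qquad
\beta=\frac{dy}{du}\ \text{ on }\Gamma,\qquad \nu=y-u\beta .
\end{equation}
Expanding $y$ in the local coordinate $u$ or $1/u$, one finds that $\beta$ is
continuous on $\Omega\cup\Gamma$. One also finds that $\beta$ and $\nu$ are real
analytic along $\Gamma$, including at the poles, where
$y=u\beta(\mu_j)+\nu(\mu_j)+O(1/u)$. We call $(\beta(\mu_j))_j$ the
{\em spectrum} of the curve, and $(\beta(x_i))_i$ its {\em diagonal}.

\begin{prop}\label{hcProp1}
Let $d\in\DD(\lambda)$ have a proximal normal $a$ with distinct entries. Then
there is a hyperbolic curve with spectrum $\lambda$ and diagonal $d$ such that
$y(x_i)=-\ii a_i$ for every $i$. Its components of degree one or two have genus
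zero.
\end{prop}

\begin{proof}
Let $B$ be a normal matrix with eigenvalues $\lambda$ and diagonal $d$, and let
$N$ be the diagonal matrix with entries $-\ii a_i$. For every normal $B'$ we have
\begin{equation}\label{hcEq2}
\re\langle a,\diag B'\rangle=\tr(N\wedge B').
\end{equation}
By (\ref{avEq1}), this function is stationary at $B$ along every path
$B'=e^{\ii sY}Be^{-\ii sY}$ with $Y$ Hermitian. That gives
$[N_1,B_2]=[N_2,B_1]$. Consequently the two matrices $Z_k(u)=N_k+uB_k$ commute
for every $u\in\C$.

Choose $c\in\R$ so that $N_1+cN_2$ has simple spectrum. The real polynomial
$\det(w-Z_1(u)-cZ_2(u))$ has no repeated factors. Its total degree equals its
degree in $w$, and hence the same holds for each irreducible factor. Let $C$ be
the normalization of the projective plane curve that it defines, with the
involution induced by conjugation. The components on which $u$ has degree one
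or two come from lines and conics, so they have genus zero.

At all but finitely many points of $C$, the number $w$ is a simple eigenvalue of
$Z_1(u)+cZ_2(u)$, and $Z_k(u)$ acts on its eigenspace as a scalar $y_k$. This is
a real rational function of $u$ and $w$. It satisfies
$|y_k|\leq\|N_k\|+|u|\,\|B_k\|$, which gives (ii). When $u$ is real all of the
eigenvalues are real, which gives (i).

Number the zeros of $u$ so that $y(x_i)$ is the $i$th diagonal entry of $N$.
First-order perturbation theory gives $\beta(x_i)=d_i$. The values of $y/u$ on a
fibre of $u$ are the joint eigenvalues of $B+N/u$, and on letting $u\to\infty$
we find that the spectrum of the curve is $\lambda$.
\end{proof}

The converse construction yields real matrices. This will be essential in
Section \ref{S:tp}.

\begin{prop}\label{hcProp2}
For every hyperbolic curve of degree $n$ there are pairs $N$, $B$ of real
symmetric $n\times n$ matrices and a real meromorphic map $v:C\to\C^n$, not
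identically zero on any component, such that $N_1+\tau B_1$ and $N_2+\tau B_2$
commute for all $\tau$, and
\begin{equation}\label{hcEq3}
(N_k+uB_k)v=y_kv,\qquad k=1,2 .
\end{equation}
Moreover, $N$ is diagonal with entries $y(x_i)$, and the normal matrix $B$ has
the spectrum and the diagonal of the curve.
\end{prop}

\begin{proof}
By taking direct sums we may assume that $C$ is connected. For a meromorphic
function $\phi$, let $\Tr\phi$ be the rational function
$\tau\mapsto\sum_{u(p)=\tau}\phi(p)$. The trace of a differential is holomorphic
over any set above which the differential is holomorphic. Hence
\begin{equation}\label{hcEq4}
\dv(\phi\,du)\geq-mD\ \Longrightarrow\
\Tr\phi\text{ is a polynomial of degree at most }m-2 .
\end{equation}

Since $u$ is unramified on $\Gamma$, we have $\dv(du)=R+\bar R-2D$ with $R$
supported in $\Omega$. Fix $o\in\Gamma$ and put $r=\deg R$. The Jacobian of $C$
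is a divisible group, so $R-ro=2F+\dv h$ for some divisor $F$ and some
meromorphic function $h$. Put $\rho(p)=h(p)\overline{h(\bar p)}$. This is a real
meromorphic function which is nonnegative on $\Gamma$, and
$$
\dv(du/\rho)=2\Theta,\qquad \Theta=F+\bar F+ro-D .
$$

Write $L(G)=\{\phi:\dv\phi+G\geq0\}$. When $G=\bar G$, this space is the
complexification of its subspace of real functions. If $\phi\in L(\Theta)$ is
real, then $\Tr(\phi^2/\rho)=0$ by (\ref{hcEq4}). For real $\tau$ every term of
this trace is nonnegative, so $\phi=0$. Thus $L(\Theta)=0$. Since $2\Theta$ is
canonical, the Riemann--Roch theorem gives
$$
\dim L(\Theta+D)=n+\dim L(\Theta-D)=n .
$$

For real $\phi,\psi\in L(\Theta+D)$, the function $\Tr(\phi\psi/\rho)$ is
constant by (\ref{hcEq4}), and this constant defines a positive definite inner
product. Let $v$ be the column vector formed from an orthonormal basis. Then
$$
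\sum_{u(p)=\tau}\frac{v(p)v(p)^T}{\rho(p)}=\mathbf 1 .
$$
So for all but finitely many $\tau\in\C$, the $n$ vectors $v(p)/\sqrt{\rho(p)}$
are the columns of a complex orthogonal matrix. By (\ref{hcEq4}) again,
$$
\sum_{u(p)=\tau}y_k(p)\frac{v(p)v(p)^T}{\rho(p)}=N_k+\tau B_k
$$
with $N_k$ and $B_k$ real symmetric. The commutation and (\ref{hcEq3}) follow.

The line spanned by $v(p)$ extends holomorphically to every $p\in C$. For
$p\in\Gamma$, let $e(p)$ be a real unit vector on that line. By continuity, these
vectors form an orthonormal basis over every point of $\R\cup\{\infty\}$. At the
poles we obtain $Be(\mu_j)=\beta(\mu_j)e(\mu_j)$. At the other points of
$\Gamma$, differentiation of $(N+uB)e=ye$ gives
\begin{equation}\label{hcEq5}
e(p)^TBe(p)=\beta(p),\qquad e(p)^TNe(p)=\nu(p).
\end{equation}
It remains to pass to the basis $e(x_1),\dots,e(x_n)$.
\end{proof}

On $\Omega$, (\ref{hcEq3}) gives $\beta=v^*Bv/v^*v$. Applying this to one
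component $C'$, we see that {\em $\beta(\Omega'\cup\Gamma')$ lies in the convex
hull of the spectrum of $C'$.}

\begin{rem}[Real orthogonal matrices]
Propositions \ref{avProp}, \ref{hcProp1} and \ref{hcProp2} already show that,
for every $\lambda\in\C^n$, the set $\DD(\lambda)$ consists of the vectors
$M\diag(O\Lambda O^T)$ with $M\in\AV_n$ and $O$ real orthogonal. Here $\Lambda$
is the diagonal matrix with entries $\lambda_j$.
\end{rem}

\section{Tangent planes.}\label{S:tp}

We call $\lambda$ {\em generic} if its entries are distinct and no three of them
are collinear. Throughout this section $\lambda$ is generic, $d$ is a special
point of $\DD(\lambda)$, and $C$ is the curve of Proposition \ref{hcProp1}. Our
purpose is to determine the topology of $C$.

\begin{thm}\label{tpThm}
Let $C'$ be a component of degree at least three. Then $\beta$ is injective on
$\Omega'$. Moreover, the poles $\mu_j\in C'$ for which $\lambda_j$ is a vertex of
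the convex hull of the spectrum of $C'$ all lie on a single circle of $\Gamma'$.
\end{thm}

For $p\in\Gamma$, consider the pair of meromorphic functions
$$
\eta^p=(\eta^p_1,\eta^p_2)=y-\nu(p)-u\beta(p).
$$
The equations $\eta^p=0$ define the tangent line at $p$ of the space curve
$(u,y)$. The proof of Theorem \ref{tpThm} rests on two lemmas about these
functions.

\begin{lem}\label{tpLem1}
For every $p\in\Gamma$ we have $\im(\overline{\eta_1^p}\,\eta_2^p)\geq0$ on all
of $\Omega$.
\end{lem}

\begin{proof}
Take the real matrices $N,B$ of Proposition \ref{hcProp2}. Then $B$ has
eigenvalues $\lambda$ and diagonal $d$, and (\ref{hcEq2}) holds. Since
$[N_1,B_2]=[N_2,B_1]$, the matrix
$$
W=N_1B_2-N_2B_1=B_2N_1-B_1N_2
$$
is symmetric.

Let $Y$ be real symmetric. The commutators $[Y,B_k]$ are antisymmetric, so the
diagonal of $e^{\ii sY}Be^{-\ii sY}$ is $d+O(s^2)$. The right side of
(\ref{avEq1}) is then $O(s^4)$. The coefficient of $s^2$ on the left must
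therefore be nonpositive, which means that
\begin{equation}\label{tpEq1}
0\leq\tfrac12\tr\bigl(N\wedge[Y,[Y,B]]\bigr)=\tr(WY^2)-\tr(N\wedge YBY).
\end{equation}

By continuity we may assume that $u(p)$ is finite. Replace $N$ by $N-\nu(p)$ and
$B$ by $B-\beta(p)$, and redefine $W$ accordingly. This preserves the symmetry of
$W$ and the inequality (\ref{tpEq1}), while (\ref{hcEq3}) becomes
$(N+uB)v=\eta^pv$. For $e=e(p)$ we now have
$$
Ne=-u(p)Be,\qquad e^TNe=e^TBe=0,\qquad We=-u(p)[B_2,B_1]e=0 .
$$
Take $Y=ew^T+we^T$ with $w\in\R^n$. Then $\tr(WY^2)=w^TWw$, and
$$
\tr(N\wedge YBY)=2\,(w^TNe)\wedge(w^TBe)=0 .
$$
Thus $W$ is positive semidefinite.

On $\Omega$ we have $Wv=(\eta_1^pB_2-\eta_2^pB_1)v$ and
$v^*Bv/v^*v=\im\eta^p/\im u$. Hence
$$
0\leq\frac{v^*Wv}{v^*v}
=\frac{\eta_1^p\im\eta_2^p-\eta_2^p\im\eta_1^p}{\im u}
=\frac{\im(\overline{\eta_1^p}\,\eta_2^p)}{\im u}.\qedhere
$$
\end{proof}

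\begin{lem}\label{tpLem2}
Let $p_0\in\Gamma$ lie on a component of degree at least two. Let $C'$ be any
component on which $\eta_1^{p_0}$ and $\eta_2^{p_0}$ are linearly independent over
$\R$. Then no nontrivial real combination of these two functions vanishes at a
point of $\Omega'$. In particular, $\beta(p_0)\notin\beta(\Omega')$.
\end{lem}

\begin{proof}
The independence persists for $p\in\Gamma$ near $p_0$. So
$\phi_p=\eta_2^p/\eta_1^p$ is a meromorphic function on $\Omega'$ that is not a
real constant. By Lemma \ref{tpLem1} and the open mapping theorem, it is
holomorphic and $\im\phi_p>0$. A zero in $\Omega'$ of a nontrivial real
combination must therefore be a zero of $\eta_1^p$.

Suppose that $\eta_1^{p_0}(q_0)=0$ with $q_0\in\Omega'$. Choose a small closed
disc about $q_0$ on whose boundary $\eta_1^{p_0}$ does not vanish. For $p$ near
$p_0$, Rouch\'e's theorem shows that $\eta_1^p$ has a zero in this disc, and
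Cauchy's formula shows that $\phi_p$ depends smoothly on $p$ there.

On the component of $p_0$ the function $dy/du$ is nonconstant, since it takes
distinct values at the poles of $u$. We can therefore fix such a $p$ at which
$\tau=u(p)$ is finite and $\dot\beta=d\beta/d\tau$ is nonzero. Let $q$ be a zero
of $\eta_1^p$ in the disc. Since $\dot\nu=-\tau\dot\beta$, we have
$\partial_\tau\eta^p=(\tau-u)\dot\beta$. Differentiating the identity
$\eta_2^p=\phi_p\eta_1^p$ in $\tau$, with $q$ held fixed, gives
$$
(\tau-u(q))\bigl(\dot\beta_2-\phi_p(q)\dot\beta_1\bigr)=0 .
$$
This is impossible, because $u(q)$ and $\phi_p(q)$ are not real.

Finally, if $\beta(q)=\beta(p_0)$ with $q\in\Omega'$, then $\eta^{p_0}(q)\in\R^2$.
Some nontrivial real combination would then vanish at $q$.
\end{proof}

By a {\em plane} we mean an expression $\ell=c_0+c_1u+c\cdot y$, where
$c_0,c_1\in\R$ and $c\in\R^2$ are not all zero. If $\ell$ vanishes identically on
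a component, then $c\neq0$ and the spectrum of that component lies on the line
$c_1+c\cdot z=0$. Otherwise, on a component of degree $m$, $\dv\ell+D$ is an
effective divisor of degree $m$ that is invariant under the involution. We call
it the {\em section} by $\ell$. The local expansions of $y$ show that the section
has a multiple point at $p\in\Gamma$ if and only if $\ell=c\cdot\eta^p$.

\begin{proof}[Proof of Theorem \ref{tpThm}]
Let $m\geq3$ be the degree of $C'$. Since $\lambda$ is generic, no plane vanishes
identically on $C'$. Let $\mathcal P$ be the set of planes that have a zero in
$\Omega'$. These are the expressions
$$
c\cdot\bigl(y-\nu(q)-u\beta(q)\bigr),\qquad q\in\Omega',\quad 0\neq c\in\R^2,
$$
so $\mathcal P$ is connected. By Lemma \ref{tpLem2}, the real points of a section
by $\ell\in\mathcal P$ are simple. Simple real points remain real under small
real perturbations. Hence the number of points of the section on each circle of
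$\Gamma'$ is constant on $\mathcal P$, and so is the number in $\Omega'$.

We compute these numbers with one convenient plane. Let $\lambda_j$ be a vertex
of the convex hull of the spectrum of $C'$. Choose an affine function
$g(z)=c_1+c\cdot z$ that is negative at $\lambda_j$ and positive on the rest of
that spectrum, and put $\psi=c_1u+c\cdot y$. The function
$\im\psi/\im u=g\circ\beta$ takes both signs on $\Omega'$, so $\psi(q)$ is real
for some $q\in\Omega'$. Thus $\ell=\psi-\psi(q)$ belongs to $\mathcal P$. Its
section contains $q$ and $\bar q$, and so has at most $m-2$ real points.

A circle $K\subseteq\Gamma'$ that carries $m_K$ poles is cut by them into $m_K$
arcs. Along each arc $u$ runs from $-\infty$ to $+\infty$, and near $\mu_k$ we
have $\ell=g(\lambda_k)u+O(1)$. So $\ell$ has a zero on every arc that does not
end at $\mu_j$. There are at least $m-2$ such arcs. It follows that the section
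has exactly one point in $\Omega'$, exactly $m_K-2$ points on the circle $K$
through $\mu_j$, and exactly $m_K$ points on every other circle $K$. Since these
numbers do not depend on the plane, the circle through $\mu_j$ does not depend
on the vertex $\lambda_j$.

Suppose that $\beta(q)=\beta(q')$ with $q,q'\in\Omega'$. Choose $c\neq0$
orthogonal to $\nu(q)-\nu(q')$. The plane $c\cdot(y-\nu(q)-u\beta(q))$ vanishes
at both points, and so $q=q'$.
\end{proof}

\section{Diagonals of normal matrices.}\label{S:dg}

We can now prove the two descriptions of $\DD(\lambda)$, beginning with the
general one. A {\em circle domain} is an open disc from which finitely many
disjoint closed subdiscs, its {\em holes}, have been removed. A {\em Poisson
kernel} at a boundary point $\mu$ is a positive harmonic function on the domain
that tends to zero at every other boundary point. It is unique up to a positive
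factor.

\begin{defn}\label{dgDef}
Let $\Omega$ be a disjoint union of circle domains, and let $\mu_1,\dots,\mu_n$
be distinct boundary points, at least one on each component. Let $h_j$ be a
Poisson kernel at $\mu_j$, extended by zero to the other components. Suppose that
$\sum_jh_j$ and $\sum_j\lambda_jh_j$ have single-valued harmonic conjugates.
Choose a holomorphic function $u$ with $\im u=\sum_jh_j$, and let $x_1,\dots,x_n$
be its zeros on $\partial\Omega$, in any order. The vector with entries
$$
d_i=\lim_{q\to x_i}\frac{\sum_j\lambda_jh_j(q)}{\sum_jh_j(q)}
$$
is called a {\em Poisson mean} of $\lambda$.
\end{defn}

To see that this makes sense, choose holomorphic functions $y_1,y_2$ with
$\im y=\sum_j\lambda_jh_j$, where $\lambda_j\in\R^2$. By reflection, $u$ and $y$
extend to real meromorphic functions on the double of $\Omega$. The function $u$
has a simple pole at each $\mu_j$, and $y/u\to\lambda_j$ there. We obtain a
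hyperbolic curve with spectrum $\lambda$, and the Poisson mean is its diagonal.

\begin{thm}\label{dgThm1}
Let $\lambda\in\C^n$ be generic, and let $g$ be the number of its entries that are
not vertices of their convex hull. Let $\mathcal H(\lambda)$ be the closure of
the set of Poisson means of $\lambda$ for which $\Omega$ has at most $g$ holes
in all. Then
$$
\DD(\lambda)=\{Mx: M\in\AV_n,\ x\in\mathcal H(\lambda)\}.
$$
For arbitrary $\lambda$, the set $\DD(\lambda)$ is the Hausdorff limit of these
sets along any sequence of generic lists that converges to $\lambda$.
\end{thm}

\begin{proof}
The inclusion $\supseteq$ follows from Proposition \ref{hcProp2} and
Lemma \ref{avLem}. For the other inclusion, Proposition \ref{avProp} shows that
it is enough to consider a special point $d$. Let $C$ be its curve.

For a component of degree one or two, $\Omega'$ is a disc. For any other
component, Theorem \ref{tpThm} and invariance of domain show that $\Omega'$ is
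homeomorphic to an open subset of the plane. By Koebe's theorem, the bordered
surface $\Omega'\cup\Gamma'$ is conformally equivalent to the closure of a circle
domain. Every boundary circle carries a pole. By Theorem \ref{tpThm}, all but one
of them carry only poles $\mu_j$ for which $\lambda_j$ is not a vertex. So there
are at most $g$ holes in all.

Normalize the Poisson kernel $h_j$ to have the same singularity at $\mu_j$ as
$\im u$. The maximum principle gives $\im u=\sum_jh_j$ and
$\im y=\sum_j\lambda_jh_j$. Thus $d$ is a Poisson mean.

The last assertion holds because the Hausdorff distance from $\DD(\lambda)$ to
$\DD(\lambda')$ is at most $|\lambda-\lambda'|$.
\end{proof}

We call $\lambda$ a {\em convex list} if it is a limit of lists of the consecutive
vertices of convex $n$-gons; for $n\leq2$ every list is convex. Points taken in
cyclic order on the boundary of a planar convex body, with repetitions allowed,
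form a convex list. To see this, approximate the body by strictly convex ones.

\begin{thm}\label{dgThm2}
Let $\lambda\in\C^n$ be a convex list. A vector $d\in\C^n$ is the diagonal of a
normal matrix with eigenvalue list $\lambda$ if and only if $d$ is a
rearrangement of $MS\lambda$ for some $M\in\AV_n$ and $S\in\CC_n$.
\end{thm}

We need some facts about (\ref{inEq1}), the first of which is classical. A
partition of $\{1,\dots,n\}$ is {\em noncrossing} if there are no indices
$j<l<k<r$ with $j,k$ in one block and $l,r$ in another.

\begin{lem}\label{dgLem}
\begin{enumerate}
\item[(i)] Every $S\in\CC_n$ is the entrywise square of a real orthogonal matrix.
\item[(ii)] Suppose that a hyperbolic curve is the Riemann sphere with its usual
conjugation, and that $\mu_1<x_1<\dots<\mu_n<x_n$. Then its diagonal is
$S\lambda$, where $\lambda$ is its spectrum and $S$ is given by (\ref{inEq1}).
\item[(iii)] A direct sum of squared Cauchy matrices over the blocks of a
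noncrossing partition belongs to $\CC_n$.
\end{enumerate}
\end{lem}

\begin{proof}
Because the nodes interlace, we have
$$
f(x)=\prod_k\frac{x-x_k}{x-\mu_k}=1+\sum_j\frac{w_j}{\mu_j-x},\qquad w_j>0 .
$$
Computing $w_j$ and $f'(x_i)$ from the product, we find that
\begin{equation}\label{dgEq1}
s_{ij}=\frac{w_j}{(\mu_j-x_i)^2f'(x_i)} .
\end{equation}
Consider the $n$ vectors $(\sqrt{w_j}/(\mu_j-x_i))_j$. The $i$th has squared
length $f'(x_i)$. The inner product of the $i$th and the $k$th is
$(f(x_i)-f(x_k))/(x_i-x_k)=0$. This proves (i) for the matrices (\ref{inEq1}),
and compactness extends it to $\CC_n$.

In (ii) we have $u=cf$ for a real constant $c$, and $y$ differs by a constant
from $c\sum_j\lambda_jw_j/(\mu_j-x)$. So the assertion follows from
(\ref{dgEq1}).

For (iii) we use induction on the number of blocks. Some block is an interval
$I=\{k,\dots,l\}$. By induction and approximation, we may assume that the
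remaining indices carry a single squared Cauchy matrix, with nodes $\mu_j,x_j$
for $j\notin I$. Choose $t$ with $x_{k-1}<t<\mu_{l+1}$, ignoring an inequality if
its node is absent. Let $\mu_j',x_j'$ be the nodes of the block $I$, and put
$$
\mu_j=t+\epsilon\mu_j',\qquad x_j=t+\epsilon x_j',\qquad j\in I .
$$
For small $\epsilon>0$ all $2n$ nodes interlace. Suppose that $i,j$ lie in one of
the two index sets and $m$ lies in the other. Then the factor
$$
\frac{(x_i-\mu_m)(\mu_j-x_m)}{(\mu_j-\mu_m)(x_i-x_m)}
$$
of (\ref{inEq1}) tends to $1$ as $\epsilon\to0$. So the two diagonal blocks tend
to the given matrices. The remaining entries tend to zero, since all of these
matrices are doubly stochastic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dgThm2}]
Sufficiency follows from Lemma \ref{dgLem}(i) and Lemma \ref{avLem}.

For necessity, note that $\AV_n$ and $\CC_n$ are compact and that $\DD(\lambda)$
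varies continuously with $\lambda$. We may therefore assume that the $\lambda_j$
are distinct and are the consecutive vertices of their convex hull $P$. In
particular, $\lambda$ is generic. The set $\AV_n$ is invariant under conjugation
by permutation matrices. By Proposition \ref{avProp}, it is thus enough to show
that every special point $d$ is a rearrangement of $S\lambda$ with $S\in\CC_n$.

Let $C$ be the curve of $d$. As in the proof of Theorem \ref{dgThm1}, now with
$g=0$, every $\Omega'$ is a disc. Recall that $\beta$ maps $\Omega'\cup\Gamma'$
continuously into $P$, and that $\beta(\mu_j)=\lambda_j$. We will use the fact
that two paths in $P$ must meet if their endpoints are pairs of vertices that
separate each other on $\partial P$.

We claim first that the poles occur on each circle $\Gamma'$ in the cyclic order
of their indices, up to reversal. This is automatic in degree at most three.
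Otherwise, take four poles, arranged in two pairs that do not separate each other
on $\Gamma'$. Join the two pairs by disjoint arcs through $\Omega'$. By
Theorem \ref{tpThm} and Lemma \ref{tpLem2}, the images of these arcs under
$\beta$ are disjoint. So the corresponding pairs of vertices do not separate each
other. Of the three pairings of four points on a circle, exactly one is
separating. Hence the separation relations on $\Gamma'$ and on $\partial P$
agree, and the claim follows.

We claim next that the components of $C$ divide the poles into a noncrossing
partition. Suppose that $\mu_j,\mu_k\in C'$ and $\mu_l,\mu_r\in C''$ violate
this, where $\deg C'\geq\deg C''$. Join $\mu_j$ to $\mu_k$ through $\Omega'$. The
image of this path under $\beta$ meets the image of each of the two arcs of
$\Gamma''$ from $\mu_l$ to $\mu_r$. The points of intersection lie in the convex
hulls of both spectra, so they are not vertices of $P$. Thus there are distinct
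points $p_1,p_2\in\Gamma''$ with $\beta(p_1),\beta(p_2)\in\beta(\Omega')$.

By Lemma \ref{tpLem2}, for $i=1,2$ some plane $\ell_i=c^{(i)}\cdot\eta^{p_i}$
vanishes identically on $C'$. The spectrum of $C'$ is then collinear, so $C'$ and
$C''$ both have degree two. A plane that vanishes on $C'$ is determined up to a
factor by the line through $\lambda_j$ and $\lambda_k$. So we may take
$\ell_1=\ell_2=\ell$. A section of $C''$ has degree two, and cannot have multiple
points at both $p_1$ and $p_2$. Hence $\ell$ vanishes identically on $C''$ as
well. This makes four vertices of $P$ collinear, which is a contradiction.

By the first claim, each component can be identified with the Riemann sphere in
such a way that Lemma \ref{dgLem}(ii) applies, with the poles in the order of
their indices. By the second claim and Lemma \ref{dgLem}(iii), the direct sum $S$
of the resulting matrices belongs to $\CC_n$. The diagonal $d$ of $C$ is a
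rearrangement of $S\lambda$.
\end{proof}

\begin{rem}[Three projections]
Take the vertices of a triangle with multiplicities $r_1,r_2,r_3$, and pass to
barycentric coordinates. Let $J$ be the $n\times3$ matrix whose columns are the
indicators of three consecutive intervals of lengths $r_1,r_2,r_3$.
Theorem \ref{dgThm2} then reads as follows. The columns of an $n\times3$ matrix
are the diagonals of three projections with ranks $r_1,r_2,r_3$ and sum
$\mathbf 1$ if and only if, after a permutation of its rows, the matrix has the
form $MSJ$ with $M\in\AV_n$ and $S\in\CC_n$.
\end{rem}

\section{Operators with finite spectrum.}\label{S:op}

We return to the setting of Theorem \ref{inThm}. Let
$X=\{\zeta_1,\dots,\zeta_r\}$ be the vertex set of a convex polygon, numbered in
cyclic order. Let $\mathcal K_n\subseteq\C^n$ be the set of rearrangements of the
vectors
$$
MS\,(\zeta_{k_1},\dots,\zeta_{k_n})^T,\qquad
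M\in\AV_n,\quad S\in\CC_n,\quad k_1\leq\dots\leq k_n .
$$
For a complex sequence $d=(d_1,d_2,\dots)$, put
$$
\epsilon_n=\sum_{i>n}\dist(d_i,X),\qquad
\delta_n=\min_{z\in\mathcal K_n}\sum_{i=1}^n|d_i-z_i| .
$$
The sequences considered in Theorem \ref{inThm} are those with
$\epsilon_0<\infty$.

\begin{thm}\label{opThm}
There is a constant $c>0$, depending only on $X$, such that the following are
equivalent for every sequence $d$ with $\epsilon_0<\infty$.
\begin{enumerate}
\item[(i)] $d\in\DD(X)$.
\item[(ii)] Every point of $X$ is a limit point of $d$, and
$\delta_n\leq c\sqrt{\epsilon_0\epsilon_n}$ for every $n\geq1$ with
$\epsilon_n\leq1/c$.
\item[(iii)] Every point of $X$ is a limit point of $d$, and
$\liminf_n\delta_n=0$.
\end{enumerate}
\end{thm}

\begin{proof}
By Theorem \ref{dgThm2}, $\mathcal K_n$ is the set of diagonals of the normal
$n\times n$ matrices whose spectrum is contained in $X$.

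Let $(e_i)$ be the standard basis of $\ell^2$, and let $R_n$ be the projection
onto the span of $e_1,\dots,e_n$. Let $\xi_i$ be a point of $X$ nearest to $d_i$,
and let $Q_k$ be the diagonal projection onto the coordinates with
$\xi_i=\zeta_k$. Then $\zeta_k$ is a limit point of $d$ if and only if $Q_k$ has
infinite rank.

We begin with an estimate that is essentially contained in \cite{Arv}. Let
$A=\sum_k\zeta_kP_k$, where the $P_k$ are any projections with sum $\mathbf 1$,
and put $T_k=P_k-Q_k$. Then
\begin{equation}\label{opEq1}
\langle T_ke_i,e_i\rangle=\pm\|T_ke_i\|^2,
\end{equation}
with the minus sign exactly when $\xi_i=\zeta_k$. For each $k$ there is a real
linear functional that is at least $1$ at every $\zeta_l-\zeta_k$, $l\neq k$.
Applying it to $\langle Ae_i,e_i\rangle-\zeta_k$ when $\xi_i=\zeta_k$, we obtain a
constant $\kappa=\kappa(X)$ such that
\begin{equation}\label{opEq2}
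\sum_l\|T_le_i\|^2=2\sum_{l\neq k}\langle P_le_i,e_i\rangle
\leq\kappa\,|\langle Ae_i,e_i\rangle-\xi_i| .
\end{equation}
We also note that for a self-adjoint operator $T$, the Hilbert--Schmidt norm
satisfies
\begin{equation}\label{opEq3}
\|T-R_nTR_n\|_2^2\leq2\sum_{i>n}\|Te_i\|^2 .
\end{equation}

(i)$\implies$(ii): Let $A$ have diagonal $d$, with every $P_k$ of infinite rank.
In what follows, implied constants depend only on $X$. By (\ref{opEq2}) we have
$\|T_k\|_2=O(\sqrt{\epsilon_0})$. In particular, every $Q_k$ has infinite rank.
Put
$$
H=\sum_kkP_k,\qquad H_n=\sum_kk\,(Q_k+R_nT_kR_n).
$$
By (\ref{opEq2}) and (\ref{opEq3}), $\|H_n-H\|_2=O(\sqrt{\epsilon_n})$. When
$\epsilon_n$ is small enough, the spectrum of $H_n$ lies within $1/4$ of
$\{1,\dots,r\}$. Let $P_k'$ be the spectral projection of $H_n$ for the part near
$k$. Integrating the resolvent identity over the circle $|z-k|=1/2$ gives
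$\|P_k'-P_k\|_2=O(\sqrt{\epsilon_n})$.

The projections $P_k'$ have sum $\mathbf 1$ and commute with $R_n$. So the first
$n$ diagonal entries of $\sum_k\zeta_kP_k'$ form an element of $\mathcal K_n$.
Writing $T_k'=P_k'-Q_k$, we find from (\ref{opEq1}) that
$$
\sum_i|\langle(P_k'-P_k)e_i,e_i\rangle|
\leq\|T_k'-T_k\|_2\bigl(\|T_k'\|_2+\|T_k\|_2\bigr)
=O(\sqrt{\epsilon_0\epsilon_n}).
$$
This gives (ii). The implication (ii)$\implies$(iii) is clear.

(iii)$\implies$(i): Restrict $n$ to a subsequence along which $\delta_n\to0$.
Choose a normal $n\times n$ matrix with spectrum in $X$ whose diagonal attains
$\delta_n$. Let $A^{(n)}=\sum_k\zeta_kP_k^{(n)}$ be its direct sum with the
diagonal operator $(\xi_{n+1},\xi_{n+2},\dots)$. The diagonal of $A^{(n)}$ is at
$\ell^1$-distance $\delta_n+\epsilon_n$ from $d$. By (\ref{opEq2}), the operators
$T_k^{(n)}=P_k^{(n)}-Q_k$ satisfy
$$
\sum_{i>m}\|T_k^{(n)}e_i\|^2\leq\kappa(\epsilon_m+\delta_n+\epsilon_n),
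\qquad m\geq0 .
$$
Pass to a further subsequence along which all of their matrix entries converge.
The last estimate and (\ref{opEq3}) show that each $T_k^{(n)}$ then converges in
Hilbert--Schmidt norm. The limits $P_k$ of the $P_k^{(n)}$ are projections with
sum $\mathbf 1$. They are compact perturbations of the $Q_k$, so they have
infinite rank. The operator $\sum_k\zeta_kP_k$ has diagonal $d$.
\end{proof}

Thus, if a rapidly accumulating sequence clusters at every vertex and is not a
diagonal, then one of its finite initial segments already violates the
inequality in (ii).

\section{An example, and final remarks.}\label{S:fr}

Let $n\geq3$, $\omega=e^{2\pi\ii/n}$ and $\lambda=(\omega,\omega^2,\dots,\omega^n)$.
By M\"obius invariance we may place the nodes of (\ref{inEq1}) on the unit
circle. Take $\mu_j=\omega^j$ and $x_j=e^{\ii\theta}\omega^j$, with
$0<\theta<2\pi/n$. Then
$$
s_{ij}=\Bigl|\frac1n\sum_{k=0}^{n-1}e^{\ii k\theta}\omega^{k(i-j)}\Bigr|^2,
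\qquad
S\lambda=\frac{(n-1)e^{\ii\theta}+e^{-\ii(n-1)\theta}}{n}\,\lambda .
$$
The scalar factor traces one arc of the hypocycloid with $n$ cusps, and cyclic
rearrangements give the other arcs. Averaging over the one-block partition
produces $z\lambda$ for every $z$ in the enclosed region.

No other multiple of $\lambda$ is a diagonal. Indeed, if $B$ has eigenvalues
$\lambda$ and diagonal $z\lambda$, then $\Lambda^*B$ is a special unitary matrix
with trace $nz$. The normalized traces of such matrices fill exactly that region
\cite{Kai}; compare \cite{ZKSS}. So in this example the squared Cauchy matrices
mark the exact limit of what is possible. For $n=3$, a real affine change of
coordinates turns the first three terms of Arveson's counterexample into a
rearrangement of $-\lambda/2$, whereas the hypocycloid crosses the negative axis
at $-1/3$.

Our descriptions are parametrizations. We do not give a system of inequalities
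for $\DD(\lambda)$, and we do not know whether every vector $S\lambda$, with
$S\in\CC_n$ and $\lambda$ the vertex list of a convex $n$-gon, lies on the
relative boundary of $\DD(\lambda)$. In infinite dimensions we have treated the
rapidly accumulating sequences of \cite{Arv}. Sequences whose distances to the
boundary of the polygon are summable, but whose distances to its vertices are
not, are covered neither by Theorem \ref{opThm} nor by the theorem of \cite{MT}
quoted in the introduction.

\end{document}
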